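\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sy}{\mathbb S}
\newcommand{\NA}{\mathfrak B}
\newcommand{\FK}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\br}{\mathrm{br}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Moduli of curves and the relations of the Nichols algebra of transpositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

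\begin{document}

\begin{abstract}
A word in the transpositions of $\Sy_n$ describes a branched cover of a disc, and the genus of this cover decomposes the Nichols algebra $\NA_n$ of transpositions. We prove that holomorphic forms of top degree on the moduli spaces $\Mb_{g,\ell}$, with $\ell>g\geq1$, give minimal defining relations of genus $g$. Thus the family $(\NA_n)$ has non-quadratic minimal relations in every positive genus.

In genus one we compute all Betti numbers of $\NA_n$, for all $n$, and determine the degrees and multiplicities of all minimal relations. The first one appears for $n=16$ in degree $24$, and Ramanujan's cusp form accounts for those of degree $33$.
\end{abstract}

\maketitle

``Le superflu, chose tr\`es n\'ecessaire.'' (Voltaire)

\section{Introduction}

Kapranov and Schechtman \cite{KS} identified connected bialgebras in a braided monoidal category with factorized perverse sheaves on $\sym(\CC)$. In their dictionary, Nichols algebras correspond to intermediate extensions from configuration spaces. Carnovale, Esposito and Rubio y Degrassi \cite{CER-A,CER} developed truncations of both sides, with a view to the problem of presenting Nichols algebras by generators and relations.

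\medskip

The best known instance of this problem concerns the Nichols algebra $\NA_n$ of the transpositions in $\Sy_n$. Its quadratic relations define the Fomin--Kirillov algebra $\FK_n$ \cite{FK,MS}. The two algebras agree for $n\leq5$, and it was long expected that they always do. Recently, $\NA_n$ was shown to be infinite-dimensional for $n\geq6$ \cite{AAHLRV}, and Zhang \cite{Zh} found by computer a relation of degree $14$ in $\NA_6$ that does not hold in $\FK_6$. This leaves the question of what the missing relations are. We show that they include automorphic forms.

\medskip

Let $\mu=(\mu_1,\ldots,\mu_\ell)$ be the cycle type of $\sigma\in\Sy_d$, with $d\geq2$. A word of $k$ transpositions that generate $\Sy_d$ and have product $\sigma$ describes a connected cover of a disc, whose genus $g$ is given by
\begin{equation}\label{eq:k}
k=2g-2+\ell+d.
\end{equation}
Let $\Tor_i(g,\mu)$ be the corresponding component of $\Tor_i^{\NA_d}(\CC,\CC)$. The minimal relations of degree at least three of all the algebras $\NA_n$ are assembled from the spaces $\Tor_2(g,\mu)$, see Lemma \ref{lem:genus}. Zhang's element has $g=2$ and $\mu=(1^6)$.

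Our main results are as follows. We write $p_g$ for the dimension of the space of holomorphic forms of top degree on a smooth projective model.

\medskip

\noindent{\bf Theorem A. }Let $\ell>g\geq1$ and $\mu=(2^{\ell-g+1},1^{g-1})$. Then
\[\dim\Tor_2(g,\mu)\geq 2\,p_g(\MM_{g,\ell}).\]
In particular, for every $g\geq1$ and all large $n$, the algebra $\NA_n$ has non-quadratic minimal relations of genus $g$ (Theorem \ref{thm:forms}, Corollary \ref{cor:every}).

\medskip

For $g=1$ these forms are the cusp forms of weight $\ell+1$ for $SL_2(\mathbb Z)$. In this genus we obtain a complete answer. Let $G_\ell(t)$ and $w_\ell(t)$ be the Poincar\'e polynomials of $\Mb_{1,\ell}$ and $\Mb_{0,\ell+1}$, with $w_1=1$. They are known from \cite{Ge,Ke}. Put $q=t^2$, $\widetilde w_1=1$ and $\widetilde w_m=qw_m$ for $m\geq2$. There are unique polynomials $K_\ell(t)$ of degree at most $\ell$ such that
\begin{equation}\label{eq:K}
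F_\ell(t)-q^{\ell+1}F_\ell(t^{-1})=(1-q)G_\ell(t),\qquad F_\ell:=\sum_{\pi}K_{|\pi|}\prod_{B\in\pi}\widetilde w_{|B|}.
\end{equation}
Here $\pi$ runs over the set partitions of $\{1,\ldots,\ell\}$, and $|\pi|$ is the number of blocks.

\medskip

\noindent{\bf Theorem B. }For every $\mu$, with $k=d+\ell$,
\[
\sum_i\dim\Tor_i(1,\mu)\,t^{k-i}=G_\ell+\sum_\pi q^{|\pi|-1}\big(\varepsilon_\pi K_{|\pi|}-1-q\big)\prod_{B\in\pi}w_{|B|},
\]
where $\varepsilon_\pi=0$ if $\pi$ has a block $\{i\}$ with $\mu_i=1$, and $\varepsilon_\pi=1$ otherwise (Theorem \ref{thm:one}).

\medskip

\noindent{\bf Theorem C. }The space $\Tor_2(1,\mu)$ vanishes unless $\mu=(2^\ell)$. In that case its dimension is the coefficient of $t^\ell$ in $K_\ell$. The map $\FK_n\to\NA_n$ is bijective in genus at most one if and only if $n\leq15$ (Theorem \ref{thm:relations}).

\medskip

For $g\geq2$ we obtain only the lower bound of Theorem A. Since $n$ grows with $g$ and $\ell$, we make no claim about finite presentation of a single $\NA_n$.

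The link between Nichols algebras and Hurwitz spaces is due to \cite{ETW,KS}. The closest earlier work is that of Chang \cite{Ch}, who studied the invariant cohomology of $\NA_n$ for $n\leq5$ through compactified Hurwitz spaces. We use instead the cone of principal parts of Ekedahl, Lando, Shapiro and Vainshtein \cite{ELSV}, which is available for all $n$. The method of recovering intersection cohomology from purity and duality goes back to \cite{KL}. It was applied to moduli of curves and to symmetric products in \cite{DP,Saw}.

\medskip

In Section 2 we express $\Tor_i(g,\mu)$ as the intersection cohomology of a cone. Section 3 relates this cone to $\Mb_{g,\ell}$. Theorem A is proved in Section 4, and Theorems B and C in Section 5. A table of symbols closes the paper.

\section{Preliminaries}

We work over $\CC$. Intersection complexes $\IC$ are normalized to be the constant sheaf in degree $0$ on the smooth locus.

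\subsection{The genus decomposition}
Let $V_n$ have a basis $v_\tau$ indexed by the transpositions in $\Sy_n$, with braiding
\[c(v_\tau\otimes v_{\tau'})=-v_{\tau\tau'\tau}\otimes v_\tau.\]
Let $\NA_n=T(V_n)/J$ be its Nichols algebra, and let $\FK_n$ be the quotient of $T(V_n)$ by the quadratic part of $J$. The space of minimal relations is
\[J/(V_nJ+JV_n)\simeq\Tor_2^{\NA_n}(\CC,\CC).\]
The signs in \cite{FK} differ from ours by a twist with a $2$-cocycle of $\Sy_n$ \cite{Ve}. Such a twist only rescales monomials, so our results hold for both conventions.

The \emph{type} of a word $\tau_1\cdots\tau_k$ is the pair $(\sigma,\pi)$, where $\sigma$ is its product and $\pi$ is the partition of $\{1,\ldots,n\}$ into orbits of $\langle\tau_1,\ldots,\tau_k\rangle$. Its \emph{genus} $g$ is defined by
\[2g=k-n+2|\pi|-\ell(\sigma),\]
where $\ell(\sigma)$ counts all cycles, including fixed points.

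Types form a monoid with product $(\sigma\sigma',\pi\vee\pi')$. Let $\mathcal V_n$ be the category of $\Sy_n$-equivariant vector spaces graded by this monoid. It is braided by $v\otimes v'\mapsto\sigma v'\otimes v$ for $v$ of type $(\sigma,\pi)$, because $\sigma\pi'\vee\pi=\pi'\vee\pi$. With the action $\sigma v_\tau=\mathrm{sgn}(\sigma)v_{\sigma\tau\sigma^{-1}}$, the braided space $V_n$ is an object of $\mathcal V_n$. Hence $\NA_n$ and its homology are graded by degree and type.

For $\sigma\in\Sy_d$ of cycle type $\mu$, the space $\Tor_i(g,\mu)$ is the component of $\Tor_i^{\NA_d}(\CC,\CC)$ of degree \eqref{eq:k} and type $(\sigma,\pi)$, where $\pi$ has one block.

\begin{lem}\label{lem:genus}
In degrees $k\geq3$, the minimal relations of $\NA_n$ of type $(\sigma,\pi)$ vanish unless $\pi$ has exactly one block $B$ with $|B|>1$. In that case they form the space $\Tor_2(g,\mu)$, where $\mu$ is the cycle type of $\sigma|_B$.

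The map $\FK_n\to\NA_n$ is bijective in genus at most $g$ if and only if there are no minimal relations of degree at least $3$ and genus at most $g$.
\end{lem}
\begin{proof}
The part of the bar complex of type $(\sigma,\pi)$ involves only the transpositions inside blocks of $\pi$. They generate the super tensor product of the algebras $\NA_{|B|}$, $B\in\pi$, so the first claim follows from the K\"unneth formula. Adding a letter at either end of a word raises its genus by $0$ or $1$. This gives the second claim.
\end{proof}

\subsection{Hurwitz cones}
Let $j$ be the inclusion of the configuration space $\sym^k_{\neq}(\CC)$ in $\sym^k(\CC)$. We use the following result of \cite[\S3.3]{KS}.

\begin{thm}[Kapranov--Schechtman]\label{thm:KS}
Let $V$ be an object of a $\CC$-linear abelian braided monoidal category $\mathcal V$ with exact tensor product. Let $\mathcal L_k$ be the local system on $\sym^k_{\neq}(\CC)$ with fibre $V^{\otimes k}$, on which the braid generators act by $-c$. Then, in $\mathcal V$, the part of degree $k$ of $\Tor_i^{\NA(V)}(\mathbf 1,\mathbf 1)$ is isomorphic to the stalk $\mathcal H^{-i}(j_{!*}\mathcal L_k[k])_0$.
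\end{thm}

\begin{remark}
Let $\mathcal F=j_{!*}\mathcal L_k[k]$. In the notation of \cite{CER}, the kernel of ${}^p(j_{\leq k-1})_!\,j_{\leq k-1}^*\mathcal F\to\mathcal F$ is supported on the small diagonal, with fibre $\mathcal H^{-2}(\mathcal F)_0$. So the minimal relations of degree $k$ measure how far $\mathcal F$ is from the extension by zero of its truncation.
\end{remark}

Fix $g$, $\mu$ and $\sigma$. The braid group acts on the $k$-tuples of transpositions that generate $\Sy_d$ and have product $\sigma$, and this action is transitive \cite{Kl}. Let $\sym^k_0\simeq\CC^{k-1}$ be the space of effective divisors of degree $k$ with sum zero. The action defines a connected covering $\Hur_{g,\mu}$ of the locus of reduced divisors. The \emph{Hurwitz cone} $X_{g,\mu}$ is the normalization of $\sym^k_0$ in $\Hur_{g,\mu}$.

A point of $\Hur_{g,\mu}$ is a simply branched function $f$ on a smooth curve of genus $g$, with labelled poles $p_i$ of orders $\mu_i$, and with a \emph{framing}, that is, a choice of a root $f^{1/\mu_i}$ near each $p_i$. Indeed, a framing singles out in each cycle the sheet over $+\infty$ on which the root is positive, and this amounts to numbering the sheets compatibly with $\sigma$. The group $\Gamma_\mu=\prod_i\mathbb Z/\mu_i$ acts by changing the framing. Rescaling $f$ gives a $\CC^*$-action that contracts $X_{g,\mu}$ to its vertex $0$.

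For $V=V_d$, the operators $-c$ permute the words by Hurwitz moves. Since $X_{g,\mu}\to\sym_0^k$ is finite, Theorem \ref{thm:KS} gives
\begin{equation}\label{eq:tor}
\Tor_i(g,\mu)\simeq\mathcal H^{k-i}(\IC_{X_{g,\mu}})_0\simeq IH^{k-i}(X_{g,\mu}).
\end{equation}

We now spell out factorization. Let $y\in X_{g,\mu}$ lie over $\sum k_jb_j$, and choose small disjoint discs around the points $b_j$. For a cover in $\Hur_{g,\mu}$ close to $y$, we call the connected components of the preimages of the discs the \emph{local components} of $y$. Each has a genus $h$ and a boundary profile $\nu$. A local component of degree one is a disc.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The points over $\sum k_jb_j$ correspond bijectively to the following data: a framed cover of the complement of the discs, a grouping of its boundary circles into local components, and the genera of these. The data must glue to a connected surface of genus $g$ with $k_j$ branch points in the $j$-th disc.
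\item Near $y$, the space $X_{g,\mu}\times\CC$ is the product of neighbourhoods of the origin in the spaces $X_{h,\nu}\times\CC$, over the local components of degree at least two. The identification is canonical once their boundary circles are labelled and framed.
\end{enumerate}
\end{lem}
\begin{proof}
The points in question are the orbits of the product of the braid groups on $k_j$ strands. So (1) follows from \cite{Kl}, applied to each local component. Restricting covers to the local components gives (2) over reduced divisors. The isomorphism extends because both sides are normal and finite over a neighbourhood of $\sum k_jb_j$.
\end{proof}

\subsection{Weights}
We use Saito's theory of weights \cite{Sai}. For a complex $\mathcal F$ of mixed Hodge modules on $Y$, put
\[e(Y,\mathcal F)=\sum_{i,j}(-1)^{i+j}\dim\mathrm{gr}^W_jH^i_c(Y,\mathcal F)\,t^j,\qquad e(Y)=e(Y,\QQ).\]
This is additive over stratifications, and $e(\CC)=q$. A bar denotes the substitution $t\mapsto t^{-1}$.

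Let $X=X_{g,\mu}$ with $k\geq2$, and let $P$ be the Poincar\'e polynomial of $IH^*(X)$. By \eqref{eq:tor}, the group $IH^j(X)$ has weights $\leq j$ as a stalk, and weights $\geq j$ as a global cohomology group. Hence it is pure. Poincar\'e duality and the support condition give
\begin{equation}\label{eq:dual}
e(X,\IC)=q^{k-1}\overline P,\qquad\deg P\leq k-2.
\end{equation}

\section{Framed maps}

In this section we recall the construction of \cite{ELSV} in the form we need.

\begin{defn}
A \emph{framed map} of type $(g,\mu)$ is a stable map $f\colon\widehat C\to\PP^1$ of arithmetic genus $g$, such that $f^{-1}(\infty)$ consists of labelled smooth points of multiplicities $\mu_i$, together with a framing. We consider framed maps up to adding a constant to $f$.
\end{defn}

\subsection{The spaces $Z_{g,\mu}$}
Assume first that $2g-2+\ell>0$. Let $(C,p_1,\ldots,p_\ell)$ be a stable curve, and let $z_i$ be a local coordinate at $p_i$. Consider the expressions
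\begin{equation}\label{eq:pp}
f_i=\zeta_i^{\mu_i}+a_{i,1}\zeta_i^{\mu_i-1}+\cdots+a_{i,\mu_i-1}\zeta_i,\qquad\zeta_i=u_i/z_i.
\end{equation}
Let $c_i$ be the coefficient of $\zeta_i$, so that $c_i=1$ if $\mu_i=1$.

For $u_i\neq0$, the expression $f_i$ is a principal part with a framing. Under a change of coordinate, $u_i$ transforms as a tangent vector, and the $a_{i,j}$ undergo a triangular polynomial substitution that is the identity at $u_i=0$. So the parameters $(u_i,a_{i,j})$ form a fibration $\mathcal P\to\Mb_{g,\ell}$ with fibre $\CC^d$. Let $Z_{g,\mu}\subset\mathcal P$ be defined by
\begin{equation}\label{eq:res}
\sum_i\mathrm{Res}_{p_i}(f_i\eta)=0\qquad\text{for all }\eta\in H^0(C,\omega_C).
\end{equation}
By Serre duality, this says that the $f_i$ are the principal parts of a function $f$ on $C$, unique up to a constant.

Blow up the loci $z_i=u_i=0$ in the universal curve over $\mathcal P$. We obtain a nodal family $\widehat C$ with local equations $z_i\zeta_i=u_i$. Over $Z_{g,\mu}$ the function $f$ extends to a framed map on $\widehat C$. When $u_i=0$, a line is attached at $p_i$, and $f$ restricts to it as the polynomial $f(p_i)+f_i(\zeta_i)$. We call this line a \emph{bubble}.

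Conversely, every non-contracted component of a framed map contains a pole. So the components that are unstable when the poles are marked have one pole and one node, and they are bubbles. Thus the points of $Z_{g,\mu}$ are exactly the framed maps.

For $g=0$ and $\ell\leq2$ we define $Z_{0,\mu}$ directly. For $\ell=1$ it is the affine space of polynomials $\zeta^d+a_2\zeta^{d-2}+\cdots+a_{d-1}\zeta$. For $\ell=2$ it is the affine space of functions $f_1(\zeta_1)+f_2(\zeta_2)$ on the curves $\zeta_1\zeta_2=s$, with $s\in\CC$ and $f_i$ as in \eqref{eq:pp}.

\subsection{The branch morphism}
By \cite{FP}, a family of stable maps to $\PP^1$ has a branch divisor that depends algebraically on the base. Its multiplicity at $b$ is a sum over the connected components $A$ of $f^{-1}(b)$. Suppose that $A$ has arithmetic genus $h$, with $h=0$ for a point, and meets $r$ non-contracted local branches of degrees $m_1,\ldots,m_r$. Then $A$ contributes
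\begin{equation}\label{eq:mult}
2h-2+r+m_1+\cdots+m_r.
\end{equation}
This is positive unless $f$ is \'etale at $A$. In a smoothing, $A$ gives a local component of genus $h$ and profile $(m_1,\ldots,m_r)$. Discarding $\infty$ and normalizing the additive constant, we obtain a morphism
\[\br\colon Z_{g,\mu}\longrightarrow\sym^k_0.\]
The points over reduced divisors are those of $\Hur_{g,\mu}$.

\begin{lem}\label{lem:proper}
The morphism $\br$ is proper, and $\br^{-1}(0)$ is the zero section. A framed map is determined, up to finitely many choices, by its branch divisor and by its connected contracted subcurves, marked with their attaching points.
\end{lem}
\begin{proof}
Suppose that $\br(f)=0$. A non-contracted component is then branched only over $0$ and $\infty$, and all nodes lie over $0$. So it is a line with one pole and at most one node, on which $f=\zeta^{\mu_i}$. Hence all the parameters vanish. The $\CC^*$-action has positive weights on the parameters. By the graded Nakayama lemma, $Z_{g,\mu}$ is therefore finite over $\Mb_{g,\ell}\times\sym^k_0$, or over $\sym^k_0$ in the two unstable cases.

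The last assertion follows from the Riemann existence theorem, since all nodes lie over the branch divisor.
\end{proof}

Let $Z^\circ_{g,\mu}$ be the open locus where every connected contracted subcurve has arithmetic genus zero. Let $X^\circ_{g,\mu}$ be the open locus where every local component has genus zero.

A stable curve of genus one consists of a \emph{core}, which is its minimal subcurve of arithmetic genus one, and of rational tails. A non-zero $\eta\in H^0(C,\omega_C)$ has no zeros on the core and vanishes on the tails. Using the coordinates $z_i=\int\eta$ on the core, equation \eqref{eq:res} becomes
\begin{equation}\label{eq:core}
\sum_{p_i\in\text{core}}u_ic_i=0.
\end{equation}
The locus $Z^\circ_{1,\mu}$ is the one where $u_i\neq0$ for some $p_i$ on the core.

\begin{prop}\label{prop:small}
For $g\leq1$, the morphism $\br$ lifts to a small resolution $\phi\colon Z^\circ_{g,\mu}\to X^\circ_{g,\mu}$. Hence $R\phi_*\QQ=\IC$ on $X^\circ_{g,\mu}$.
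\end{prop}
\begin{proof}
The space $Z^\circ_{g,\mu}$ is smooth of dimension $k-1$. This is clear for $g=0$. For $g=1$, the differential of \eqref{eq:core} does not vanish on $Z^\circ_{1,\mu}$.

Consider the stratum of divisors $\sum k_jb_j$ with given multiplicities. It has codimension $\sum(k_j-1)$. A connected contracted subcurve with $r$ attaching points has at most $r-3$ moduli, and it contributes at least $2r-2$ to one of the $k_j$, by \eqref{eq:mult}. By Lemma \ref{lem:proper}, the fibres over every non-open stratum therefore have dimension less than half its codimension. In particular, $\Hur_{g,\mu}$ is dense in $Z^\circ_{g,\mu}$.

The normalization of the closure of $Z^\circ_{g,\mu}$ in $Z_{g,\mu}$ thus maps properly and birationally to $X_{g,\mu}$. By the description of local components after \eqref{eq:mult}, the preimage of $X^\circ_{g,\mu}$ is $Z^\circ_{g,\mu}$.
\end{proof}

\begin{cor}\label{cor:zero}
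There is an isomorphism $\Tor_i(0,\mu)\simeq H^{k-i}(\Mb_{0,\ell})$, where $\Mb_{0,\ell}$ is read as a point for $\ell\leq2$. In particular, $\Tor_2(0,\mu)=0$ for $k\geq3$.
\end{cor}
\begin{proof}
For $g=0$ we have $X^\circ=X$, and we take the stalk at the vertex. For the last claim, note that $k-2\geq2\ell-4$.
\end{proof}

\section{Canonical forms and relations}

In this section we prove Theorem A. The profile is chosen so that, over a general curve, $Z_{g,\mu}$ is the cone over an even-dimensional quadric.

\begin{thm}\label{thm:forms}
Let $\ell>g\geq1$, $a=\ell-g+1$ and $\mu=(2^a,1^{g-1})$, so that $d=2\ell-g+1$ and $k=3\ell+g-1$. Then $\dim\Tor_2(g,\mu)\geq2\,p_g(\MM_{g,\ell})$.
\end{thm}
\begin{proof}
Since $\MM_{1,2}$ is rational, we may assume $\ell\geq3$. The general pointed curve then has no automorphisms. Put $X=X_{g,\mu}$ and $\delta=3g-3+\ell$. Note that $a\geq2$ and
\[k-2=\delta+2(a-1).\]

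\emph{Step 1: a product model.} On a general curve, the forms vanishing at the $g-1$ points $p_{a+1},\ldots,p_\ell$ are the multiples of one form $\eta$, and $\eta$ does not vanish at $p_1,\ldots,p_a$. Choose a smooth affine variety $M$, open and dense in $\MM_{g,\ell}$, over which this holds. After shrinking $M$, we can choose $\eta$ and the coordinates $z_i$ algebraically over $M$, with $\eta=(1+O(z_i^2))\,dz_i$ for $i\leq a$.

Equation \eqref{eq:res} for $\eta$ reads $\sum_{i\leq a}u_ic_i=0$. The other $g-1$ equations can be solved uniquely for $u_{a+1},\ldots,u_\ell$, because evaluation of forms at $p_{a+1},\ldots,p_\ell$ is surjective. Hence
\[Z_{g,\mu}|_M=M\times Q,\qquad Q=\Big\{(u,c)\in\CC^a\times\CC^a:\ \sum u_ic_i=0\Big\}.\]
This is a normal irreducible variety of dimension $k-1$, and $\CC^*$ acts on it by scaling $Q$.

Let $U\subset M\times Q$ be the smooth open subset $u\neq0$. Its framed maps have no contracted components, so $\br$ is quasi-finite on $U$ by Lemma \ref{lem:proper}. Thus a general point of $U$ lies in $\Hur_{g,\mu}$, and $\br$ lifts to an equivariant birational morphism $\phi\colon M\times Q\to X$. By Zariski's main theorem, $\phi|_U$ is an open embedding. By Lemma \ref{lem:proper}, $\phi$ maps the smooth variety $Y=M\times(Q\setminus0)$ to $X\setminus0$.

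\smallskip

\emph{Step 2: classes in intersection cohomology.} Embed $Y$ as a dense open subset of a smooth variety $\widetilde Y$ with a proper morphism $\widetilde\phi\colon\widetilde Y\to X\setminus0$ extending $\phi$. This birational morphism has a section over $\phi(U)$, so it is an isomorphism there. The decomposition theorem \cite{BBD} provides a morphism $\IC\to R\widetilde\phi_*\QQ$ that is the identity over $\phi(U)$.

Let $\Lambda=\{c=0,\ u\neq0\}$. It is a closed submanifold of $Q\setminus0$ of codimension $a-1$. For a compact subset $A\subset M$, put $S=A\times\Lambda\subset U$. The set $\phi(S)$ is the $\mathbb R_{>0}$-orbit of a compact subset of $X\setminus0$, so it is closed in $X\setminus0$. By excision we get maps
\begin{equation}\label{eq:maps}
H^{k-2}_S(U)\longrightarrow IH^{k-2}(X\setminus0)\longrightarrow H^{k-2}(\widetilde Y)\longrightarrow H^{k-2}(Y),
\end{equation}
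whose composite forgets the support. Moreover $k-2<\dim X$, so \eqref{eq:tor} gives
\[IH^{k-2}(X\setminus0)=IH^{k-2}(X)\simeq\Tor_2(g,\mu).\]

Every $\alpha\in H^\delta_c(M)$ is supported on some compact $A$, and then $\alpha\times[\Lambda]\in H_S^{k-2}(U)$. So the image of $\Tor_2(g,\mu)$ in $H^{k-2}(Y)$ under \eqref{eq:maps} contains
\[\mathrm{im}\big(H^\delta_c(M)\to H^\delta(M)\big)\otimes[\Lambda].\]

\smallskip

\emph{Step 3: non-vanishing.} The middle cohomology of the projective quadric $\PP(Q)$ has as a basis the classes of its two rulings. The multiples of the hyperplane class in this degree are spanned by their sum. By the Gysin sequence, $[\Lambda]\neq0$ in $H^{2a-2}(Q\setminus0)$.

Let $\overline M$ be a smooth projective compactification of $M$ with normal crossing boundary. Classes in $H^{\delta,0}(\overline M)\oplus H^{0,\delta}(\overline M)$ vanish on the boundary, which has dimension less than $\delta$. So they lift to $H^\delta_c(M)$. They also restrict injectively to $M$, because classes supported on a divisor have no components of these Hodge types. Hence $H^\delta_c(M)\to H^\delta(M)$ has rank at least $2p_g(\MM_{g,\ell})$, and the K\"unneth formula concludes the proof.
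\end{proof}

\begin{cor}\label{cor:every}
For every $g\geq1$ there are infinitely many $\mu$ with $\Tor_2(g,\mu)\neq0$.
\end{cor}
\begin{proof}
For $g=1$, the number $p_g(\MM_{1,\ell})$ is the dimension of the space of cusp forms of weight $\ell+1$ for $SL_2(\mathbb Z)$.

Let $g\geq2$, and let $\mathbb E$ be the Hodge bundle. Pushing forward along the forgetful maps gives
\[H^0(\Mb_{g,\ell},\omega_{\Mb_{g,\ell}})=H^0(\Mb_g,\omega_{\Mb_g}\otimes\mathbb E^{\otimes\ell}).\]
For $\ell=gm$, this space contains the sections of $\omega_{\Mb_g}\otimes(\det\mathbb E)^m$. The bundle $\det\mathbb E$ is big, and the generic automorphism for $g=2$ acts trivially on both factors. So such sections exist for infinitely many $m$. They extend to a resolution of the coarse space, which has quotient singularities.
\end{proof}

\section{Genus one}

Let $P_\mu$ be the Poincar\'e polynomial of $IH^*(X_{1,\mu})$, and put $P_{(1)}=0$. In this section $k=\sum_i(\mu_i+1)$. We derive a recursion for $P_\mu$ from \eqref{eq:dual} and solve it. Degrees of polynomials are taken in $t$.

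\subsection{The polynomials $K_\ell$}
We encode a sequence $(A_\ell)_{\ell\geq1}$ by the series $A(x)=\sum A_\ell x^\ell/\ell!$. Let $\rho_1=0$ and $\rho_\ell=e(\MM_{0,\ell+1})$ for $\ell\geq2$. Let $\Theta_\ell$ be the value of $e$ on the locus of curves without rational tails in $\Mb_{1,\ell}$. Decomposing curves into pieces, and using Poincar\'e duality, we obtain
\begin{equation}\label{eq:basic}
w=x+\rho(w),\quad G=\Theta(w),\quad\overline w(qx)=qx+q^2(w-x),\quad\overline G(qx)=G(x).
\end{equation}
Put $\kappa=x+(q-1)\rho$ and $D_\ell=\Theta_\ell-q^\ell-q^{\ell-1}$.

\begin{lem}\label{lem:K}
\begin{enumerate}
\item Equation \eqref{eq:K} has a unique solution with $\deg K_\ell\leq\ell$, and
\begin{equation}\label{eq:K2}
q\overline K(qx)-K(\kappa(x))=(q-1)\Theta(x).
\end{equation}
\item $\deg D_\ell\leq2\ell-3$. In particular, $D_1=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $K_r$ is known for $r<\ell$. Then \eqref{eq:K} equates $K_\ell-q^{\ell+1}\overline K_\ell$ with a given polynomial, which changes sign under $A\mapsto q^{\ell+1}\overline A$. So $K_\ell$ must be its part of degree at most $\ell$, and this choice works.

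By \eqref{eq:basic}, we have $\widetilde w=\kappa(w)$ and $\overline{\widetilde w}(qx)=qw$. Hence \eqref{eq:K} is \eqref{eq:K2} composed with the invertible series $w$.

(2) We have $G_\ell=\sum_\pi\Theta_{|\pi|}\prod_Bw_{|B|}$. A partition with $j$ blocks of size at least two contributes a monic polynomial of degree $2\ell-2j$. There are $2^\ell-\ell-1$ partitions with $j=1$. The claim follows because $b_1(\Mb_{1,\ell})=0$ and $b_2(\Mb_{1,\ell})=2^\ell-\ell$, see \cite{AC}.
\end{proof}

\subsection{Counting framed maps}
We encode a family $(A_\mu)$, symmetric in the parts of $\mu$, by the series
\[\sum_{\ell\geq1}\frac1{\ell!}\sum_{\mu_1,\ldots,\mu_\ell\geq1}A_\mu\,x_{\mu_1}\cdots x_{\mu_\ell}.\]
From now on $x=\sum_mx_m$, $\xi=\sum_mq^mx_m$ and $W=w(\xi)$.

A \emph{branch} is a framed map of genus zero with an extra smooth marked point, called its root, at which $f=0$. Stability is understood in the pointed sense. A branch with one pole is a bubble. The branches with $\ell\geq2$ poles are described by the parameters \eqref{eq:pp} over $\Mb_{0,\ell+1}$.

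Let $\beta$ be the series of the values of $e$ on the spaces of branches. Let $N_m$ be the corresponding series for the branches whose root lies on a non-contracted component and has ramification index $m$. Finally, let $E$ be the series of the $e(Z^\circ_{1,\mu})$.

\begin{lem}\label{lem:count}
The following identities hold:
\begin{gather}
\beta=q^{-1}\xi+\rho(W)=w\Big(\sum_mN_m\Big),\label{eq:c1}\\
q(\beta-N_1)=\kappa(\beta-x_1),\label{eq:c2}\\
E=q^{-1}\Theta(W)+(1-q^{-1})\Theta(\beta-x_1)-\Theta(\beta).\label{eq:c3}
\end{gather}
The coefficients of $\beta$, $\sum_mN_m$, $N_1$ and $E$ do not change if, in the definition of $e$, dimensions are replaced by traces of an element of $\Gamma_\mu$.
\end{lem}
\begin{proof}
Bubbles contribute $q^{-1}\xi$ to $\beta$, and the other branches contribute $W-\xi=\rho(W)$. If the root lies on a contracted component, the branch is a contracted stable rational curve to which at least two branches with non-contracted roots are attached. This proves \eqref{eq:c1}.

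For a finite set $I$, the hypersurface $\sum_{i\in I}u_ic_i=0$ in $\prod_{i\in I}\CC^{\mu_i}$ has
\begin{equation}\label{eq:quadric}
e=q^{-1}\prod_{i\in I}q^{\mu_i}+(1-q^{-1})\prod_{i\in I}\lambda_i,\qquad
\lambda_i=\begin{cases}0&\text{if }\mu_i=1,\\ q^{\mu_i-1}&\text{if }\mu_i\geq2.\end{cases}
\end{equation}
Indeed, it is an affine space if some $\mu_i=1$. Otherwise it is the product of an affine space and a split quadric cone. Both $\Gamma_\mu$ and the simultaneous rescalings of the $u_i$ lie in a torus that preserves the hypersurface. So they act trivially on its compactly supported cohomology.

We apply this to \eqref{eq:core}, over each stratum of $\Mb_{1,\ell}$. The coordinates $z_i$ on the core are unique up to a common scalar, so the monodromy on the cohomology of the fibres is trivial. Each special position on the core carries a pole or a rational tail. In the first term of \eqref{eq:quadric} a position therefore has weight $\xi+\rho(W)=W$. In the second it has weight $q^{-1}\xi-x_1+\rho(W)=\beta-x_1$. Thus the first two terms of \eqref{eq:c3} count $Z_{1,\mu}$. If the core is contracted, each position carries an arbitrary branch, which gives $\Theta(\beta)$. This proves \eqref{eq:c3}.

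The series $\beta-N_1$ counts the branches on which $df$ vanishes at the root. For bubbles the condition is $c_i=0$, which gives $q^{-1}(q^{-1}\xi-x_1)$. For another branch, choose an affine coordinate $z$ on the component of the root, with the root at infinity, and put $z_i=z-z(p_i)$. The condition is then $\sum u_ic_i=0$, summed over the $p_i$ on this component. As above, these branches give $q^{-1}\rho(W)+(1-q^{-1})\rho(\beta-x_1)$. Adding the two contributions proves \eqref{eq:c2}.

All the decompositions used are $\Gamma_\mu$-equivariant, so the last assertion follows as well.
\end{proof}

\subsection{The Betti numbers}
We can now compute the series $P$ of the polynomials $P_\mu$.

\begin{thm}\label{thm:one}
The group $\Gamma_\mu$ acts trivially on $IH^*(X_{1,\mu})$, and
\begin{equation}\label{eq:main}
P=D(w(x))+q^{-1}K\big(q(w(x)-x_1)\big).
\end{equation}
\end{thm}

Since $\Theta(w)=G$, taking coefficients and using \eqref{eq:tor} gives Theorem B.

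\begin{proof}
Let $\widehat P$ be the right-hand side of \eqref{eq:main}. For a series $A$, let $A^\vee$ be obtained by applying the bar to the coefficients and replacing $x_m$ by $q^{m+1}x_m$. Let $A(N)$ be obtained by replacing $x_m$ by $N_m$.

\smallskip

\emph{Step 1: $\deg\widehat P_\mu\leq k-2$.} By Lemma \ref{lem:K}, the first term of \eqref{eq:main} contributes in degree at most $2\ell-3\leq k-3$. The second term contributes
\[\sum_\pi\varepsilon_\pi\,q^{|\pi|-1}K_{|\pi|}\prod_{B\in\pi}w_{|B|}.\]
The summand for $\pi$ has degree at most $-2+\sum_Bn_B$, where $n_B=3$ for a singleton and $n_B=2|B|-1$ otherwise. If $\varepsilon_\pi=1$, then $n_B\leq\sum_{i\in B}(\mu_i+1)$. Equality holds only for $B=\{i\}$ with $\mu_i=2$. This proves the bound.

\smallskip

\emph{Step 2: $q^{-1}\widehat P^\vee=E+\widehat P(N)$.} By \eqref{eq:basic} and \eqref{eq:c1}, we have $w(x)^\vee=\overline w(q\xi)=q^2\beta$. Together with \eqref{eq:c1} and \eqref{eq:c2}, this gives
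\begin{align*}
q^{-1}\widehat P^\vee&=q^{-1}\overline D(q^2\beta)+\overline K\big(q(\beta-x_1)\big),\\
\widehat P(N)&=D(\beta)+q^{-1}K\big(\kappa(\beta-x_1)\big).
\end{align*}
By \eqref{eq:K2}, the difference of the terms in $K$ is $(1-q^{-1})\Theta(\beta-x_1)$. In the difference of the terms in $D$ we may replace $D$ by $\Theta$, because $q^r+q^{r-1}$ is fixed by $A\mapsto q^{2r-1}\overline A$. Moreover
\[\overline\Theta(q^2\beta)=\overline G(q\xi)=G(\xi)=\Theta(W).\]
So this difference is $q^{-1}\Theta(W)-\Theta(\beta)$, and \eqref{eq:c3} gives the claim.

\smallskip

\emph{Step 3: the same recursion for $P$.} We argue by induction on $k$. The case $\mu=(1)$ holds because $D_1=0$. Fix $\mu$ with $d\geq2$, and compute $e(X,\IC)$ for $X=X_{1,\mu}$ by strata. The vertex contributes $P_\mu$. The open subset $X^\circ$ contributes $e(Z^\circ_{1,\mu})$, by Proposition \ref{prop:small}.

Every other point $y$ has exactly one local component of genus one. Let $\nu=(\nu_1,\ldots,\nu_r)$ be its profile. Then $\nu\neq(1)$ and $\sum(\nu_j+1)<k$. Translate the divisor so that this component lies over $0$. As the total genus is one, the complement of the component consists of $r$ surfaces of genus zero, one for each boundary circle. Each contains a pole, so they determine a partition of $\{1,\ldots,\ell\}$.

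Cap the $j$-th surface with the disc $z\mapsto z^{\nu_j}$. By Lemma \ref{lem:local}(1), this identifies the locus $S$ of points with given partition and given $\nu$ with a space of $r$-tuples. The $j$-th entry is a translate of a point of a Hurwitz cone of genus zero, together with a local component over $0$ that is a disc of degree $\nu_j$. For a cover of degree one this datum is unique. On each stratum, the identification is an isomorphism of finite coverings of a configuration space, hence algebraic.

By Lemma \ref{lem:local}(2), on each stratum $\mathcal H^*(\IC_X)$ is the tensor product of a local system with fibre $IH^*(X_{1,\nu})$ and of the sheaves $\mathcal H^*(\IC)$ of these $r$ cones. Indeed, the other local components are unchanged, and the discs contribute trivial factors by Corollary \ref{cor:zero}. All these local systems have finite monodromy and are pure of weight equal to their degree. So the identification respects $e$.

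The $r$ boundary circles are distinguished by the blocks of the partition. Hence the monodromy of the first factor comes from $\Gamma_\nu$, and it is trivial by induction. By Proposition \ref{prop:small}, the other factors are the direct images of the constant sheaves on the spaces of framed maps. On a framed map, a local component that is a disc of degree $\nu_j$ corresponds to a smooth point of ramification index $\nu_j$. Therefore $e(S,\IC)$ is $P_\nu$ times the product of the corresponding coefficients of $N_{\nu_1},\ldots,N_{\nu_r}$.

Summing over all strata and using \eqref{eq:dual}, we find that
\[q^{-1}P^\vee=E+P(N)\]
holds for the coefficient of $\mu$.

\smallskip

\emph{Step 4: conclusion.} By Steps 2 and 3 and the induction hypothesis, $A=P_\mu-\widehat P_\mu$ satisfies $t^{2k-2}\overline A=A$. Since $\deg A\leq k-2$, it follows that $A=0$.

The stratification in Step 3 is $\Gamma_\mu$-equivariant, and $\Gamma_\mu$ acts on the factor $IH^*(X_{1,\nu})$ through $\Gamma_\nu$, hence trivially. Also, $\widehat P(N)$ depends only on $\sum_mN_m$ and $N_1$. By the last assertion of Lemma \ref{lem:count}, the same argument shows that every element of $\Gamma_\mu$ has graded trace $\widehat P_\mu$ on $IH^*(X)$. So the action is trivial, and the induction is complete.
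\end{proof}

\begin{example}
Theorem \ref{thm:one} gives $P_{(2)}=P_{(1,1)}=P_{(2,1)}=P_{(3)}=1$ and $P_{(1,1,1)}=P_{(2,2)}=1+t^2$. The class in $\Tor_4(1,(1,1,1))$ is dual to the polynomial generator of degree four in the cohomology of $\FK_3$ found in \cite{SV}.
\end{example}

\subsection{The relations}
It remains to read off the coefficient of $t^{k-2}$.

\begin{thm}\label{thm:relations}
\begin{enumerate}
\item The space $\Tor_2(1,\mu)$ vanishes unless $\mu=(2^\ell)$. The dimension $r_\ell$ of $\Tor_2(1,(2^\ell))$ is the coefficient of $t^\ell$ in $K_\ell$. These relations have degree $3\ell$.
\item We have $r_\ell=0$ for $\ell\leq7$, $r_8=1$, $r_9=0$ and $r_{11}=2$.
\item The map $\FK_n\to\NA_n$ is bijective in genus at most one if and only if $n\leq15$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \eqref{eq:tor}, $\dim\Tor_2(1,\mu)$ is the coefficient of $t^{k-2}$ in $P_\mu$. By Step 1 above, this degree can be reached only when all $\mu_i=2$, and only by the term $q^{\ell-1}K_\ell$.

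(2) We solve \eqref{eq:K} using the Betti numbers given by \cite{Ge,Ke}. The second column of the table lists the coefficients of $1,q,q^2,\ldots$ in the palindromic polynomial $G_\ell$, up to the middle. The third lists the coefficients of $q,q^2,\ldots$ in $F_\ell-K_\ell$, which depends only on $K_1,\ldots,K_{\ell-1}$.

\begin{center}\footnotesize
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l|l}
$\ell$&$G_\ell$&$F_\ell-K_\ell$&$K_\ell$\\ \hline
1&1&0&$1$\\
2&1, 2&1&$1$\\
3&1, 5&4, 1&$1$\\
4&1, 12, 23&11, 12, 1&$1$\\
5&1, 27, 102&26, 76, 31, 1&$1$\\
6&1, 58, 421, 756&57, 363, 408, 73, 1&$1+q^2$\\
7&1, 121, 1612, 5077&120, 1485, 3627, 1856, 162, 1&$1+7q^2$\\
8&1, 248, 5802, 31072, 52402&247, 5526, 25602, 28857, 7528, 346, 1&$1+29q^2+14q^3+q^4$
\end{tabular}
\end{center}

\noindent For instance, $r_8=(52402-31072)-(28857-7528)=1$. The polynomial $G_\ell$ is even in $t$ for $\ell\leq10$, and the odd part of $G_{11}$ is $2t^{11}$. By \eqref{eq:K}, the same holds for $K_\ell$.

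(3) This follows from (1), (2), Lemma \ref{lem:genus} and Corollary \ref{cor:zero}.
\end{proof}

Thus $\NA_{16}$ has exactly one minimal relation of genus one for each fixed-point-free involution in $\Sy_{16}$. For $g=1$ and $\ell=11$ the bound of Theorem \ref{thm:forms} is attained: in $\NA_{22}$, the two minimal relations of genus one and degree $33$ attached to each such involution come from the cusp form of weight $12$ and its complex conjugate.

\bigskip

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
SYMBOL&DESCRIPTION&PLACE\\ \hline
$\NA_n$, $\FK_n$&Nichols algebra and its quadratic cover&Section 2.1\\
$\Tor_i(g,\mu)$&homology of genus $g$ and profile $\mu$&Section 2.1\\
$X_{g,\mu}$, $\Gamma_\mu$&Hurwitz cone, changes of framing&Section 2.2\\
$e$&weight polynomial&Section 2.3\\
$Z_{g,\mu}$, $\br$&framed maps, branch morphism&Section 3\\
$G_\ell$, $w_\ell$&Poincar\'e polynomials of $\Mb_{1,\ell}$, $\Mb_{0,\ell+1}$&Section 1\\
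$K_\ell$&solution of the duality recursion&\eqref{eq:K}\\
$\rho$, $\Theta$, $\kappa$, $D$&auxiliary series&Section 5.1\\
$\beta$, $N_m$, $E$&series of branches and framed maps&Section 5.2
\end{tabular}
\end{center}

\end{document}
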